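\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Bf}{\mathcal{B}_f}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dive}{div}
\def\Xint#1{\mathchoice{\XXint\displaystyle\textstyle{#1}}%
{\XXint\textstyle\scriptstyle{#1}}{\XXint\scriptstyle\scriptscriptstyle{#1}}%
{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
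\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\def\av{\Xint-}

\begin{document}

\title[Branch sets of quasiregular mappings]{A dimension bound of optimal order for branch sets of quasiregular mappings between subRiemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the branch set of a non-constant quasiregular mapping between equiregular subRiemannian manifolds of homogeneous dimension $Q$ has Hausdorff dimension at most $Q-c/K_I$, where $K_I$ is the inner dilatation and $c>0$ depends only on $Q$. The order $1/K_I$ is optimal for every $Q\ge3$, and the estimate appears to be new even in Euclidean space. We also obtain a polynomial bound for the image of the branch set. Discreteness and openness are not assumed: we prove that Reshetnyak's theorem holds on all equiregular subRiemannian manifolds, and in particular on all Carnot groups.
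\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $M$ and $N$ are connected, oriented, equiregular subRiemannian $n$-manifolds of homogeneous dimension $Q\ge2$. A continuous mapping $f\in N^{1,Q}_{loc}(M,N)$ has an approximate $P$-differential $Df$ almost everywhere. Write $J_f=\det Df$, and let $\|Df\|$ and $\ell_f$ be the largest and the smallest stretching of $Df$ on horizontal vectors. We call $f$ \emph{(analytically) quasiregular} if
\begin{equation}\label{eq:qr}
\|Df\|^Q\le KJ_f\qquad\text{almost everywhere}
\end{equation}
for some constant $K\ge 1$. Its \emph{inner dilatation} $K_I=K_I(f)$ is then the least number $K_I\ge1$ with $J_f\le K_I\ell_f^Q$ almost everywhere; one has $K_I\le K^{Q-1}$. The \emph{branch set} $\Bf$ consists of the points near which $f$ is not a homeomorphism onto an open set.

The metric theory starts instead from a \emph{branched cover}, that is, a continuous, discrete, open and sense-preserving map. Such a map is \emph{weakly metrically $H$-quasiregular} if
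\[
h_f(x)=\liminf_{r\to0}\frac{\sup\{d(f(x),f(z)):d(x,z)\le r\}}{\inf\{d(f(x),f(z)):d(x,z)=r\}}
\]
is finite everywhere and at most $H$ almost everywhere. Guo, Nicolussi Golo, Williams and Xuan \cite{GNWX} proved that $\Bf$ and $f(\Bf)$ are null sets for these mappings, as F\"assler, Lukyanenko and Peltonen \cite{FLP} had expected.

In $\R^n$ more is known. Sarvas \cite{Sa} bounded $\dimH f(\Bf)$, and Bonk and Heinonen \cite{BH} bounded $\dimH\Bf$, by $n-\eta(n,K)$ with $\eta>0$. Their constants involve a compactness argument. Onninen and Rajala \cite{OR} later obtained computable ones, and examples of Gehring and V\"ais\"al\"a \cite{GV} show that $\eta\to0$ as $K\to\infty$ if $n\ge3$. The most general result is due to Guo and Williams \cite[Corollary 1.3]{GW}. For branched covers with linear dilatation everywhere at most $H$ between suitable Ahlfors $Q$-regular metric manifolds, they bound both dimensions by $Q-\eta$, where $\eta$ depends on $H$ and on the data of the spaces. These proofs go through porosity. We know of no earlier result that determines the order of $\eta$, or gives a polynomial lower bound for it, even in $\R^3$. Our main result is the following.

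\begin{thmA}\label{thm:A}
There is $c=c(Q)>0$ such that every non-constant quasiregular mapping $f\colon M\to N$ satisfies
\[
\dimH\Bf\le Q-\frac{c}{K_I(f)},\qquad \dimH f(\Bf)\le Q-\frac{c}{K_I(f)^{Q/(Q-1)}}.
\]
In particular, if $f$ is a weakly metrically $H$-quasiregular branched cover, then $\dimH\Bf\le Q-cH^{1-Q}$ and $\dimH f(\Bf)\le Q-cH^{-Q}$.
\end{thmA}

The constant does not depend on $M$, on $N$ or on the local index. Up to its value, the first estimate is best possible.

\begin{thmA}\label{thm:B}
For $n\ge3$ there is $C=C(n)$ such that for every $K\ge C$ some non-constant quasiregular mapping $f\colon\R^n\to\R^n$ has $K_I(f)\le K$ and $\dimH\Bf\ge n-C/K$.
\end{thmA}

We do not know whether the other three exponents in Theorem \ref{thm:A} are optimal; see Section \ref{sec:open}.

The idea of the proof of Theorem \ref{thm:A} is to replace porosity by a hole-filling inequality. Near a point of index $m\ge2$ we regard the fiber $f^{-1}(y)$ as an $m$-tuple, and we let $u(y)$ be its $\ell^Q$-distance to a compact family of fibers that consist of one point. A form of Newman's theorem says that the fibers cannot all be small on a ball. We turn this fact into the inequality
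\[
|\{u\circ f\le t\}|\le C(Q)\,K_I\,|\{t<u\circ f<4t\}|.
\]
The choice of the $\ell^Q$-distance makes the constant independent of $m$. Iteration gives decay of order $t^{c/K_I}$, and the dimension bound follows.

This argument needs $f$ to be a branched cover. Whether \eqref{eq:qr} implies this is asked in \cite[Section 3.6]{GNWX}. In $\R^n$ it is Reshetnyak's theorem \cite{Ri}. Heinonen and Holopainen \cite{HH} treated Carnot groups of Heisenberg type, and Basalaev and Vodopyanov \cite{BV} allowed unbounded distortion in those groups. Their arguments use a smooth homogeneous norm with $Q$-harmonic logarithm. In general Carnot groups, Isangulova \cite{Is} proved discreteness and openness assuming that $f$ is quasilight, and Kleiner, M\"uller and Xie \cite{KMX2} established several other parts of Reshetnyak's theory. We answer the question in full.

\begin{thmA}\label{thm:C}
Let $f\in N^{1,Q}_{loc}(M,N)$ be continuous and non-constant. Suppose that \eqref{eq:qr} holds with a function $K\ge1$ that belongs to $L^p_{loc}(M)$ for some $p>Q-1$. Then $f$ is a branched cover.
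\end{thmA}

In $\R^n$ this is the theorem of Villamor and Manfredi \cite{VM}, and it fails for $p=n-1\ge2$ by an example of Hencl and Rajala \cite{HR}. Our proof uses no $Q$-harmonic functions. We show that a suitable push-forward of a cut-off function has finite $Q$-energy. This gives a logarithmic bound for the mean multiplicity, which forces the fibers to be totally disconnected.

Section \ref{sec:pre} collects the local estimates that we need. Section \ref{sec:an} contains the proof of Theorem \ref{thm:C}, and Section \ref{sec:br} those of Theorems \ref{thm:A} and \ref{thm:B}. The proof of two integral identities used in Section \ref{sec:an} is postponed to Section \ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $Q$. A constant $C'$ may depend on all fixed data, but not on the parameter that is being sent to a limit.

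\subsection{Equiregular subRiemannian manifolds}

The tangent cone of $M$ at $o$ is a Carnot group $\G_o$, which we identify with its Lie algebra $V_1\oplus V_2\oplus\cdots$; see \cite{ABB}. Each $V_k$ carries the quotient inner product induced by the iterated bracket $V_1^{\otimes k}\to V_k$. Locally we fix a positively oriented frame $X_1,\dots,X_n$ adapted to the flag of the distribution, with weights $w_1,\dots,w_n$, whose classes in the spaces $V_k$ are orthonormal. Thus $\sum w_i=Q$, every $\G_o$ is identified with $\R^n$, and the frame has Popp volume one. Integrals, divergences and the measure $|E|$ refer to the Popp volume, and $\nabla$ is the horizontal gradient. The same notation is used on $N$.

For $\xi\in\R^n$ put $\delta_r\xi=(r^{w_i}\xi_i)_i$ and $\|\xi\|=\max_i|\xi_i|^{1/w_i}$; the Euclidean norm is $|\xi|$. Let $\exp_x\xi=\exp(\sum\xi_iX_i)(x)$, and let $\log_x$ be the local inverse. Note that $\log_xz=-\log_zx$. Set $\Phi_{x,r}=\exp_x\circ\,\delta_r$. The nilpotent approximation theorem \cite{Me,ABB} states that
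\begin{equation}\label{eq:nil}
\Phi_{x,r}^*(r^{w_i}X_i)\longrightarrow \widehat X_i^{\,o}\quad\text{in }C^\infty_{loc}(\R^n)\quad\text{as }(x,r)\to(o,0),
\end{equation}
where $\widehat X_i^{\,o}$ is the left-invariant frame of $\G_o$. Consequently $r^{-Q}$ times the pulled-back volume converges to Lebesgue measure.

The next lemma is classical \cite{NSW,Je}, apart from the dependence of the constant.

\begin{lemma}\label{lem:geom}
There is $C_0=C_0(Q)\ge1$ such that every $o\in M$ has a neighborhood $O$ and a radius $r_0>0$ with the following properties. For $x,z\in O$ and $B=B(x,r)$ with $r<r_0$:
\begin{enumerate}
\item[(a)] $\log_x$ is a chart on $O$, $C_0^{-1}\|\log_xz\|\le d(x,z)\le C_0\|\log_xz\|$, and $\Phi_{x,r}^{-1}\colon B\to(\R^n,|\cdot|)$ is $C_0/r$-Lipschitz;
\item[(b)] $C_0^{-1}r^Q\le|B|\le C_0r^Q$;
\item[(c)] $\av_B|\phi-\phi_B|\le C_0r\av_{C_0B}|\nabla\phi|$ for smooth $\phi$, where $\phi_B=\av_B\phi$.
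\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many lists of weights have sum $Q$, so fix one. Consider the stratified Lie brackets on $\R^n$ with these weights for which the standard inner product on each $V_k$ is the quotient of that on $V_1^{\otimes k}$. They form a closed set, which is bounded by the Jacobi identity, and hence compact. By \eqref{eq:nil} and a finite covering, it suffices to fix one such group $\G$ and to prove the estimates at scale one, uniformly for all frames that are sufficiently $C^2$-close to the frame of $\G$ on a large ball.

Let $P$ be a closed Euclidean ball containing $\{\|\xi\|\le1\}$ and the ball $B(0,4)$ of $\G$. For nearby frames, Gronwall's inequality shows that horizontal curves of length at most $3$ from $0$ stay in $P$. On $P$ the frame is bounded, and the volume density is bounded above and below. This gives the first inequality and the Lipschitz bound in (a), and the upper bound in (b).

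By the proof of Chow's theorem, there are a composition of horizontal flows
\[
F(\tau,p)=e^{\tau_kX_{i_k}}\circ\dots\circ e^{\tau_1X_{i_1}}(p)
\]
in $\G$ and a compact $n$-disc $D\subset\R^k$ that $F(\cdot,0)$ maps diffeomorphically onto a neighborhood of $0$. We have $F(\lambda\tau,p)=p\cdot\delta_\lambda F(\tau,0)$. After dilating $D$, we may therefore assume that $F(\cdot,p)$ maps $D$ diffeomorphically onto a neighborhood of $P$ for every $p\in P$. This persists, with uniform bounds, for nearby frames. Hence $P\subset B(0,C)$, which gives the rest of (a) and (b). Finally, the flows have Jacobians bounded above and below, so
\[
\int_P\int_P|\phi(p)-\phi(p')|\le C\int_D\int_P|\phi(p)-\phi(F(\tau,p))|\,dp\,d\tau\le C\int_{B(0,C)}|\nabla\phi|.
\]
This gives (c).
\end{proof}

A ball will be called \emph{small} if it lies well inside such a neighborhood $O$, so that Lemma \ref{lem:geom} applies to all the bounded multiples of it that occur.

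\subsection{Sobolev spaces}

We refer to \cite{HKST} for the spaces $N^{1,q}$ defined by upper gradients. For real functions they agree with the spaces $W^{1,q}$ defined by distributional horizontal derivatives, and mollifications converge locally in $W^{1,q}$; see \cite[Section 11]{HaK}. By \cite{HaK,HKST}, Lemma \ref{lem:geom} has the following consequences on a small ball $B$ of radius $r$. If $\phi\in W^{1,1}$ has compact support in $B$, then
\begin{equation}\label{eq:sob}
\|\phi\|_{Q/(Q-1)}\le C\|\nabla\phi\|_1.
\end{equation}
There is $C_1=C_1(Q)\ge3C_0$ such that, if $f\in N^{1,Q}$ takes values in a metric space and has weak upper gradient $g$, then
\begin{equation}\label{eq:sp}
\Big(\av_B\av_Bd(f(z),f(z'))^q\,dz\,dz'\Big)^{1/q}\le C(Q,q)\,r\Big(\av_{C_1B}g^Q\Big)^{1/Q},\qquad 1\le q<\infty.
\end{equation}

We write $\cH^s_\infty$ for the Hausdorff content defined by diameters. The following is the telescoping estimate of Heinonen and Koskela \cite{HeK}.

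\begin{lemma}\label{lem:cont}
Let $1\le s,q\le Q$ and $s+q>Q$. If $B$ is a small ball of radius $r$ and $\phi\in W^{1,q}(C_1B)$ is continuous, then
\[
\cH^s_\infty\big(\{x\in B:|\phi(x)-\phi_B|\ge\tfrac14\}\big)\le C(Q,s,q)\,r^{s+q-Q}\int_{C_1B}|\nabla\phi|^q.
\]
\end{lemma}

\begin{proof}
Let $x$ belong to this set and put $r_k=2^{1-k}r$. By Lemma \ref{lem:geom},
\[
\frac14\le C\sum_{k\ge0}\Big(r_k^{q-Q}\int_{B(x,C_0r_k)}|\nabla\phi|^q\Big)^{1/q}.
\]
Since $\sum_k(r_k/r)^{(s+q-Q)/q}$ converges, some $k$ satisfies
\[
r_k^s\le C(Q,s,q)\,r^{s+q-Q}\int_{B(x,C_0r_k)}|\nabla\phi|^q.
\]
Apply the $5r$-covering theorem to these balls.
\end{proof}

\begin{lemma}\label{lem:hardy}
If $\phi\in W^{1,1}$ has compact support in a small ball about $a$ and $0\le\phi\le1$, then
\[
|\{\phi=1\}|\le C\int d(x,a)|\nabla\phi(x)|\,dx.
\]
\end{lemma}

\begin{proof}
Write $|\{\phi=1\}|=\rho^Q$ and assume $\rho>0$. Apply \eqref{eq:sob} to the product of $\phi$ and $\min\{1,(d(\cdot,a)/(\eps\rho)-1)_+\}$. This gives
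\[
\big(\rho^Q-C(\eps\rho)^Q\big)^{(Q-1)/Q}\le \frac{C}{\eps\rho}\int d(x,a)|\nabla\phi|+C(\eps\rho)^{Q-1}.
\]
Choose $\eps=\eps(Q)$ small.
\end{proof}

\subsection{Differential, Jacobian and dilatation}\label{sec:def}

Let $f\in N^{1,Q}_{loc}(M,N)$ be continuous. Outside a null set, $M$ is a countable union of Borel sets on which $f$ is Lipschitz \cite{HKST}. Apply the Rademacher theorem of \cite[Section 4.5]{GNWX} at density points of these sets. For almost every $x$ we obtain a graded homomorphism $Df(x)\colon\G_x\to\G_{f(x)}$ such that
\begin{equation}\label{eq:diff}
\Phi_{f(x),r}^{-1}\circ f\circ\Phi_{x,r}\longrightarrow Df(x)\quad\text{locally in measure as }r\to0.
\end{equation}
By \eqref{eq:sp} at Lebesgue points, $\|Df\|\in L^Q_{loc}$. The gradient of a real Sobolev function is its approximate differential almost everywhere. Therefore
\begin{equation}\label{eq:chain}
|\nabla(\psi\circ f)|\le(\Lip\psi\circ f)\,\|Df\|
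\end{equation}
for Lipschitz $\psi$, where $\Lip\psi$ is the pointwise Lipschitz constant. Taking distance functions for $\psi$ shows that $\|Df\|$ is a weak upper gradient of $f$.

If $M$ and $N$ have different weights, then $Df$ is never invertible and \eqref{eq:qr} forces $f$ to be constant. We assume from now on that the weights agree. If $Df(x)$ is invertible, its singular values on $V_k$ lie between $\ell_f(x)^k$ and $\|Df(x)\|^k$, by the definition of the inner products. If it is not, then $\ell_f(x)=J_f(x)=0$. Hence
\begin{equation}\label{eq:lin}
\|Df\|\,\ell_f^{Q-1}\le|J_f|\le\|Df\|^{Q-1}\ell_f.
\end{equation}
In particular \eqref{eq:qr} implies $\|Df\|\le K\ell_f$ and $J_f\le K^{Q-1}\ell_f^Q$.

Suppose that $J_f\ge0$. Let $M_+$ be the set of those density points of the Lipschitz pieces at which $Df$ exists and $J_f>0$. For a Borel function $\phi\ge0$ define
\[
f_*\phi(y)=\sum_{x\in f^{-1}(y)\cap M_+}\phi(x).
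\]
The area formula for Lipschitz maps \cite{Mag,Ka}, applied to each piece, gives
\begin{equation}\label{eq:area}
\int_Nf_*\phi=\int_M\phi\,J_f.
\end{equation}

Finally, let $f$ be a weakly metrically $H$-quasiregular branched cover. By \cite[Section 3]{GNWX}, $f\in N^{1,Q}_{loc}$, and at almost every point $Df$ is an isomorphism with $\|Df\|\le H\ell_f$. The homotopy in \cite[Section 3.5]{GNWX} identifies the sign of $J_f$ with the local index, which is positive. By \eqref{eq:lin}, $f$ is quasiregular and $K_I(f)\le H^{Q-1}$. Thus the last sentence of Theorem \ref{thm:A} follows from the rest.

\section{Analytic foundations}\label{sec:an}

This section rests on two identities, which are proved in Section \ref{sec:app}. We write $\adj$ for the adjugate matrix.

\begin{proposition}\label{prop:id}
Let $f\in N^{1,Q}_{loc}(M,N)$ be continuous. Every point of $M$ has a neighborhood $O$ with the following properties. If $D\Subset O$ is a domain and $\psi\in C_c(N\setminus f(\partial D))$, then
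\begin{equation}\label{eq:deg}
\int_D(\psi\circ f)\,J_f=\int_N\psi(y)\deg(y,f,D)\,dy.
\end{equation}
If $\eta$ is Lipschitz with compact support in $O$ and $Y$ is a smooth horizontal vector field on $N$, then
\begin{equation}\label{eq:piola}
\int\eta\,(\dive Y\circ f)\,J_f=-\int\big\langle\nabla\eta,(\adj Df)(Y\circ f)\big\rangle.
\end{equation}
\end{proposition}

In the rest of this section $f$ satisfies the assumptions of Theorem \ref{thm:C}.

\subsection{Push-forward of test functions}

Push-forwards are a standard tool once $f$ is known to be a branched cover; see \cite{Ri,So}. The following lemma does not require this.

\begin{lemma}\label{lem:push}
Let $\eta\ge0$ be Lipschitz with compact support in a neighborhood $O$ as above. Then $f_*\eta\in W^{1,1}(N)$ and $v=(f_*\eta^Q)^{1/Q}\in W^{1,Q}(N)$, and
\[
|\nabla f_*\eta|\le f_*\big(|\nabla\eta|\,\ell_f^{-1}\big),\qquad|\nabla v|^Q\le f_*\big(|\nabla\eta|^Q\ell_f^{-Q}\big).
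\]
\end{lemma}

\begin{proof}
By \eqref{eq:qr}, $Df=0$ almost everywhere outside $M_+$. On $M_+$ we have $\adj Df=J_f\,Df^{-1}$. So \eqref{eq:area} and \eqref{eq:piola} give
\[
\Big|\int(f_*\eta)\dive Y\Big|\le\int|Y|\,f_*\big(|\nabla\eta|\,\ell_f^{-1}\big).
\]
The last factor is integrable by \eqref{eq:lin} and \eqref{eq:area}. This proves the assertions on $f_*\eta$. Applying them to $\eta^Q$ and using H\"older's inequality on each fiber, we get
\[
|\nabla v^Q|\le Q\,v^{Q-1}\Big(f_*\big(|\nabla\eta|^Q\ell_f^{-Q}\big)\Big)^{1/Q}.
\]
Moreover, $\int f_*(|\nabla\eta|^Q\ell_f^{-Q})\le\int K^{Q-1}|\nabla\eta|^Q<\infty$. Apply the chain rule to $(v^Q+\tau)^{1/Q}-\tau^{1/Q}$ and let $\tau\to0$.
\end{proof}

\subsection{Discreteness and openness}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We may assume $p<\infty$. Fix $y\in N$. We first show that $f^{-1}(y)$ is totally disconnected.

Let $\eta$ and $v$ be as in Lemma \ref{lem:push}, and put $B_k=B(y,2^{-k})$. Fix $k_0$ such that $B_{k_0}$ is small. For $k>k_0$, Lemma \ref{lem:geom} and H\"older's inequality give
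\begin{align*}
|v_{B_k}-v_{B_{k_0}}|&\le C\sum_{j=k_0}^k2^{j(Q-1)}\int_{C_0B_j}|\nabla v|\\
&\le C\int_{C_0B_{k_0}}\frac{|\nabla v|}{(d(\cdot,y)+2^{-k})^{Q-1}}\le C'k^{1-1/Q}.
\end{align*}
Together with \eqref{eq:sp} this yields
\begin{equation}\label{eq:mult}
\av_{B_k}v^Q\le C'k^{Q-1}.
\end{equation}
For large integers $L$ put
\[
a_L=\sum_{k=L}^{L^2}\frac1k,\qquad\psi_L=\frac1{a_L}\sum_{k=L}^{L^2}\frac1k\min\big\{1,(2-2^{k+1}d(\cdot,y))_+\big\}.
\]
Then $0\le\psi_L\le1$, $\psi_L(y)=1$, and $\psi_L=0$ outside $B_L$. The $k$-th summand is locally constant outside $\overline B_k\setminus B_{k+1}$. By \eqref{eq:chain}, \eqref{eq:area} and \eqref{eq:mult},
\[
\int\eta^Q\,\frac{|\nabla(\psi_L\circ f)|^Q}{K}\le\int v^Q(\Lip\psi_L)^Q\le\frac{C'}{a_L^Q}\sum_{k=L}^{L^2}\frac{k^{Q-1}}{k^Q}=C'a_L^{1-Q}\longrightarrow0.
\]
Since $\eta$ is arbitrary, H\"older's inequality shows that $\nabla(\psi_L\circ f)\to0$ in $L^q_{loc}(M)$, where $q=Qp/(p+1)>Q-1$.

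The functions $\psi_L\circ f$ converge pointwise to the indicator of $f^{-1}(y)$. By the Poincar\'e inequality and the connectedness of $M$, this indicator is almost everywhere constant. The constant is $0$, because $f$ is continuous and non-constant. Thus $(\psi_L\circ f)_B\to0$ on every small ball $B$. Lemma \ref{lem:cont} with $s=1$ now gives $\cH^1_\infty(f^{-1}(y)\cap B)=0$. Hence all fibers are totally disconnected, that is, $f$ is light.

Next let $D\Subset O$ be a domain and $y\in f(D)\setminus f(\partial D)$. Take a continuous $\psi\ge0$ with $\psi(y)>0$ and with compact support in the $y$-component of $N\setminus f(\partial D)$. The left side of \eqref{eq:deg} is positive. Otherwise $Df$ would vanish almost everywhere on a ball, and $f$ would be constant there. Thus $\deg(y,f,D)>0$. A light mapping between $n$-manifolds with this property is discrete and open, by the theorem of Titus and Young \cite{TY}; see also \cite[Chapter VI]{Ri}.
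\end{proof}

\subsection{Higher integrability}

The next result is used only for $f(\Bf)$. Its second half is Gehring's lemma with linear dependence on the constant, as in \cite{Bo}.

\begin{proposition}\label{prop:high}
If $f$ is quasiregular, then $\|Df\|\in L^{Q(1+\eps)}_{loc}$ for $\eps=cK_I^{-1/(Q-1)}$.
\end{proposition}

\begin{proof}
Put $A=K_I^{1/(Q-1)}$ and $\theta=1-1/Q$. We work in a small ball $B_0=B(x_0,R)\Subset O$ whose image lies in a small ball. Let $B$ be a ball of radius $r$ with $2B\subset B_0$, and let $\eta\ge0$ be $1/r$-Lipschitz, equal to $1$ on $B$ and to $0$ outside $2B$. Since $f_*\chi_B$ is integer-valued, $f_*\chi_B\le(f_*\eta)^{1/\theta}$. By \eqref{eq:sob} and Lemma \ref{lem:push}, $\int_BJ_f\le C(\int_{M_+}|\nabla\eta|J_f/\ell_f)^{1/\theta}$. As $J_f/\ell_f\le K_I^{1/Q}J_f^\theta$, we obtain
\begin{equation}\label{eq:rh}
\av_BJ_f\le CA\Big(\av_{2B}J_f^\theta\Big)^{1/\theta}.
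\end{equation}

Let $\omega=(R-d(\cdot,x_0))_+$ and $h=\omega^QJ_f$. If $x\in B_0$ and $\omega(x)/4<r\le5R$, then $\av_{B(x,r)}h\le\lambda_0:=5^QC_0\int_{B_0}J_f$. So for $\lambda>\lambda_0$, almost every $x$ with $h(x)>\lambda$ is the center of a ball $B$ of radius at most $\omega(x)/4$ with $\av_Bh>\lambda\ge\av_{10B}h$. On $2B$ the weight $\omega$ is comparable to $\omega(x)$, so \eqref{eq:rh} holds for $h$. It follows that
\[
|2B|\le C(A/\lambda)^\theta\int_{2B\cap\{h>c\lambda/A\}}h^\theta.
\]
The $5r$-covering theorem, applied to the balls $2B$, gives
\[
\int_{\{h>\lambda\}}h\le CA^\theta\lambda^{1-\theta}\int_{\{h>c\lambda/A\}}h^\theta.
\]
Multiply by $\eps\lambda^{\eps-1}$, where $0<\eps\le1$, and integrate over $\lambda_0<\lambda<T$. With $h_T=\min\{h,T\}$ we get
\[
\int h\,h_T^\eps\le\lambda_0^\eps\int h+C\eps A^{1+\eps}\int h\,h_T^\eps.
\]
For $\eps=c/A$ the last term can be absorbed. Let $T\to\infty$ and use \eqref{eq:qr}.
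\end{proof}

\section{Size of the branch set}\label{sec:br}

Let $f$ be non-constant and quasiregular. By Theorem \ref{thm:C} it is a branched cover. We use the basic facts on the local index $i(x,f)$ and on normal neighborhoods from \cite[Section I.4]{Ri}. In particular $\Bf=\{x:i(x,f)\ge2\}$.

\subsection{Reduction to a normal neighborhood}

Let $i(x_0,f)=m\ge2$. There are arbitrarily small connected neighborhoods $U$ of $x_0$ and $V$ of $f(x_0)$ such that $V$ is homeomorphic to $\R^n$, the map $f\colon U\to V$ is proper, and
\begin{equation}\label{eq:index}
\sum_{x\in f^{-1}(y)\cap U}i(x,f)=m\qquad\text{for all }y\in V.
\end{equation}
We choose them inside small balls, and so that Proposition \ref{prop:id} applies near $\overline U$. The set $\{x\in U:i(x,f)=m\}$ is closed in $U$, and countably many sets of this kind cover $\Bf$. It is therefore enough to estimate the dimensions of $S$ and $f(S)$ for a non-empty compact set
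\[
S\subset\{x\in U:i(x,f)=m\}.
\]
From now on $f$ denotes the restriction to $U$. By \eqref{eq:index}, $f^{-1}(f(a))=\{a\}$ for $a\in S$.

For $a\in S$ and $y\in V$ define
\[
u_a(y)=\Big(\sum_{x\in f^{-1}(y)}i(x,f)\,d(x,a)^Q\Big)^{1/Q},\qquad u=\min_{a\in S}u_a,\qquad G=\big(f_*\ell_f^{-Q}\big)^{1/Q}.
\]
The functions $u_a$ are continuous, and Minkowski's inequality gives
\begin{equation}\label{eq:mink}
|u_a-u_{a'}|\le m^{1/Q}d(a,a')\le u_a+u_{a'}.
\end{equation}
So $u$ is continuous. It vanishes on $f(S)$, and
\begin{equation}\label{eq:fiber}
f^{-1}(y)\subset\overline B(a,u_a(y)),\qquad\diam f^{-1}(y)\le2u(y).
\end{equation}
In particular $\{u\le t\}$ is compact for small $t$. By \eqref{eq:area},
\begin{equation}\label{eq:G}
\int_EG^Q\le K_I|f^{-1}(E)|\qquad\text{for Borel sets }E\subset V.
\end{equation}

By \eqref{eq:deg} and \eqref{eq:area}, $f_*1=m$ almost everywhere in $V$. Comparing with \eqref{eq:index}, we see that almost every fiber consists of $m$ points of $M_+$ of index one. Apply Lemma \ref{lem:push} to $d(\cdot,a)$ times a cut-off function that equals $1$ near the preimage of a given compact subset of $V$. We find that $u_a\in W^{1,Q}(V)$ and
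\begin{equation}\label{eq:gradu}
|\nabla u_a|\le G,\qquad|\nabla u|\le G.
\end{equation}
The second bound follows because $u$ is a uniform limit of minima of finitely many $u_a$.

Finally, for every continuous $\psi\in W^{1,Q}(V)$ we have $\psi\circ f\in W^{1,Q}_{loc}(U)$ and
\begin{equation}\label{eq:comp}
|\nabla(\psi\circ f)|\le(|\nabla\psi|\circ f)\|Df\|,\qquad\int_U|\nabla(\psi\circ f)|^Q\le Km\int_V|\nabla\psi|^Q.
\end{equation}
For smooth $\psi$ this follows from \eqref{eq:chain} and \eqref{eq:area}, and the general case follows by mollification.

\subsection{Existence of large fibers}

The following is a form of Newman's theorem for open mappings, due to McAuley and Robinson \cite{MR}. Results of this type also underlie \cite{OR,GW}. We give the classical proof by averaging, to keep track of the constant.

\begin{lemma}\label{lem:newman}
Let $\eps_1=(2C_0)^{-Q-1}$. Every ball $B(z,r)\Subset U$ contains a point $x$ with $\diam f^{-1}(f(x))\ge\eps_1r$.
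\end{lemma}

\begin{proof}
Suppose not. Let $W'=f(B(z,r/2))$ and $W=f^{-1}(W')$. These sets are open, $B(z,r/2)\subset W\subset B(z,3r/4)$, and $f\colon W\to W'$ is proper of degree $m$. Let $\xi=\Phi_{z,r}^{-1}$ and define a continuous map $b\colon V\to\R^n$ by
\[
b(y)=\frac1m\sum_{x\in f^{-1}(y)}i(x,f)\,\xi(x).
\]
By Lemma \ref{lem:geom}(a), on $\partial W$ we have
\[
|b\circ f-\xi|\le C_0\eps_1<(2C_0)^{-Q}\le|\xi|.
\]
Homotopy invariance and the product formula for the degree give
\[
\pm1=\deg(0,\xi,W)=\deg(0,b\circ f,W)=m\deg(0,b,W').
\]
This is impossible, since $m\ge2$.
\end{proof}

\subsection{A hole-filling inequality}

\begin{proposition}\label{prop:key}
For all sufficiently small $t>0$,
\[
|\{u\circ f\le t\}|\le C\int_{\{t<u<4t\}}G^Q,
\]
where $C$ depends only on $Q$.
\end{proposition}

\begin{proof}
Put $C_2=4C_0^2$ and $\Lambda=3C_2/\eps_1$. The balls in $M$ used below have radius at most $Ct$ and center within $Ct$ of $S$. Since $f$ is uniformly continuous near $S$, we may take $t$ so small that these balls, and the balls in $N$ used in Step 2, are small and compactly contained in $U$ and $V$ respectively.

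Let $\{a_j\}$ be a maximal $tm^{-1/Q}$-separated subset of $S$. Define
\[
\beta_j=t^{-1}\min\big\{(u-t)_+,\,(4t-u_{a_j})_+,\,t\big\},\qquad A_j=\{\beta_j>0\}.
\]
Each $\beta_j$ is continuous with compact support in $V$. Moreover $A_j\subset\{t<u<4t\}$, and $|\nabla\beta_j|\le t^{-1}G\chi_{A_j}$ by \eqref{eq:gradu}. The first inequality in \eqref{eq:mink} gives
\begin{equation}\label{eq:cover}
\{u=2t\}\subset\bigcup_j\{\beta_j=1\}.
\end{equation}
The second shows that $d(a_j,a_k)\le8tm^{-1/Q}$ whenever $A_j\cap A_k\ne\emptyset$. By Lemma \ref{lem:geom}(b), the overlap of the sets $A_j$ is thus bounded in terms of $Q$ alone, and
\begin{equation}\label{eq:overlap}
\sum_j\int_{A_j}G^Q\le C\int_{\{t<u<4t\}}G^Q.
\end{equation}

Let $F_j$ be the union of $\{\beta_j\ge1/2\}$ and those components of its complement that are relatively compact in $V$. Since $V$ is homeomorphic to $\R^n$ and $n\ge2$, the set $F_j$ is compact and $V\setminus F_j$ is connected. Also $\partial F_j\subset A_j$, so the boundary of the compact set $f^{-1}(F_j)$ lies in $B(a_j,4t)$ by \eqref{eq:fiber}. In the chart $\log_{a_j}$ this boundary lies in the convex box $\{\|\xi\|\le4C_0t\}$, and hence so does the set itself. Therefore
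\begin{equation}\label{eq:max}
f^{-1}(F_j)\subset\overline B(a_j,C_2t).
\end{equation}

\smallskip
\emph{Step 1: $|f^{-1}(F_j)|\le C\int_{A_j}G^Q$.}
Let $\psi=1$ on $F_j$ and $\psi=2\beta_j$ on $V\setminus F_j$. The function $1-\psi$ agrees with $(1-2\beta_j)_+$ on one component of the set where the latter is positive, and vanishes elsewhere. So $\psi$ is a continuous Sobolev function with $|\nabla\psi|\le2|\nabla\beta_j|$. Apply Lemma \ref{lem:hardy} to $\psi\circ f$. By \eqref{eq:comp}, \eqref{eq:area} and the bound $\|Df\|/J_f\le\ell_f^{1-Q}$ from \eqref{eq:lin},
\[
|f^{-1}(F_j)|\le C\int_V|\nabla\psi|\,f_*\big(d(\cdot,a_j)\,\ell_f^{1-Q}\big)\le\frac Ct\int_{A_j}G\,u_{a_j}G^{Q-1}.
\]
The last step uses H\"older's inequality on each fiber. Since $u_{a_j}<4t$ on $A_j$, Step 1 follows.

\smallskip
For $z\in U$ put
\[
I(z)=\{j:d(a_j,z)\le3\Lambda t\},\qquad e(z)=\sum_{j\in I(z)}\int|\nabla\beta_j|^Q.
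\]
By Lemma \ref{lem:geom}(b),
\begin{equation}\label{eq:e}
\int_Ue(z)\,dz\le C(\Lambda t)^Q\sum_j\int|\nabla\beta_j|^Q\le C\sum_j\int_{A_j}G^Q.
\end{equation}
In the next two steps we fix $z$ with $u(f(z))\le t$ and $e(z)<\eps_0$, where $\eps_0=\eps_0(Q)$ is chosen in Step 2.

\smallskip
\emph{Step 2: every continuum $\Gamma\subset\{u=2t\}\cap f(\overline B(z,2\Lambda t))$ lies in a single $F_j$.}
By \eqref{eq:cover} and \eqref{eq:fiber}, $\Gamma$ is covered by the sets $\{\beta_j=1\}$ with $j\in I(z)$. So we may assume that $r=\diam\Gamma>0$. Pick $y_1\in\Gamma$, let $B=B(y_1,3r)$, and put
\[
Z=\bigcup_{j\in I(z)}\{y\in B:|\beta_j(y)-(\beta_j)_B|\ge\tfrac14\}.
\]
By Lemma \ref{lem:cont} with $s=1$ and $q=Q$, we have $\cH^1_\infty(Z)\le Cr\,e(z)<r$ if $\eps_0$ is small. Since $\cH^1_\infty(\Gamma)\ge r$, some point of $\Gamma$ lies outside $Z$. Hence $(\beta_j)_B>3/4$ for some $j\in I(z)$. Since $d(\cdot,y_1)$ is $1$-Lipschitz, there is also $\rho\in(r,3r)$ such that the sphere $\{d(\cdot,y_1)=\rho\}$ misses $Z$. On this sphere $\beta_j>1/2$. By the definition of $F_j$, it follows that $\Gamma\subset B(y_1,\rho)\subset F_j$.

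\smallskip
\emph{Step 3: $f(z)\in\bigcup_jF_j$.}
By Lemma \ref{lem:newman} there is $y'\in f(B(z,\Lambda t))$ with $\diam f^{-1}(y')\ge3C_2t$. By \eqref{eq:max}, $y'$ lies in no $F_j$, and by \eqref{eq:fiber}, $u(y')>2t$. Thus the compact set $\{u=2t\}$ separates $f(z)$ from $y'$ in $V$. If a compact set separates two points of $\R^n$, $n\ge2$, then so does one of its components; this is the Phragm\'en--Brouwer property \cite[Chapter II]{Wi}. Let $\Gamma$ be such a component. It meets the connected set $f(B(z,\Lambda t))$.

We claim that $\Gamma$ lies in the open set $\Omega=f(B(z,2\Lambda t))$. Otherwise, by the boundary bumping lemma, $\Gamma$ has a subcontinuum in $\overline\Omega$ that joins $f(B(z,\Lambda t))$ to $\partial\Omega$. By Step 2 this subcontinuum lies in some $F_j$. Then $f^{-1}(F_j)$ meets both $B(z,\Lambda t)$ and the complement of $B(z,2\Lambda t)$. This contradicts \eqref{eq:max}, because $\Lambda>2C_2$.

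Step 2 now applies to $\Gamma$ itself, so $\Gamma\subset F_j$ for some $j$. The connected set $V\setminus F_j$ contains $y'$ and misses $\Gamma$. It therefore cannot contain $f(z)$. This proves Step 3.

\smallskip
We have shown that
\[
\{u\circ f\le t\}\subset\{e\ge\eps_0\}\cup\bigcup_jf^{-1}(F_j).
\]
The proposition follows from \eqref{eq:e}, Step 1 and \eqref{eq:overlap}.
\end{proof}

\subsection{The dimension estimates}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Put $\mu(t)=|\{u\circ f\le t\}|$. By Proposition \ref{prop:key} and \eqref{eq:G},
\[
\mu(t)\le CK_I\big(\mu(4t)-\mu(t)\big)
\]
for small $t$, where we may assume $C\ge1$. Iteration gives
\[
\mu(t)\le C't^\gamma,\qquad\text{where }\ \gamma=\log_4\Big(1+\frac1{CK_I}\Big)\in\Big[\frac c{K_I},\frac12\Big].
\]
Let $\phi=(1-u\circ f/t)_+$. Then $\phi=1$ on $S$. By \eqref{eq:G}, \eqref{eq:gradu} and \eqref{eq:comp},
\[
\int\phi\le\mu(t),\qquad\int|\nabla\phi|^Q\le KK_Im\,t^{-Q}\mu(t).
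\]
Fix $s\in(Q-\gamma,Q)$. Cover $S$ by balls $B$ of radius $t$, centered on $S$, such that the balls $C_1B$ have bounded overlap. For each of them,
\[
\cH^s_\infty(S\cap B)\le C't^s\Big(t^{-Q}\int_B\phi+\int_{C_1B}|\nabla\phi|^Q\Big).
\]
Indeed, this is trivial if $\phi_B\ge1/2$, and otherwise it follows from Lemma \ref{lem:cont}. Summing over the balls, we get $\cH^s_\infty(S)\le C't^{s-Q+\gamma}$, which tends to $0$ with $t$. Hence $\dimH S\le Q-\gamma$. Since $\gamma$ depends only on $Q$ and $K_I$, we conclude that $\dimH\Bf\le Q-\gamma$.

For the image we use the dimension distortion theorem for Sobolev maps \cite{BTW}. On a locally Ahlfors $Q$-regular space with a local $Q$-Poincar\'e inequality, a continuous map with an upper gradient in $L^p_{loc}$, $p>Q$, sends sets of dimension at most $s<Q$ to sets of dimension at most
\[
\frac{ps}{p-Q+s}\le Q-\frac{p-Q}{p}\,(Q-s).
\]
Take $s=Q-\gamma$ and $p=Q(1+\eps)$, with $\eps$ from Proposition \ref{prop:high}. This gives $\dimH f(\Bf)\le Q-cK_I^{-1-1/(Q-1)}$. The assertion on weakly metrically quasiregular mappings was reduced to these estimates in Section \ref{sec:def}.
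\end{proof}

\subsection{Sharpness}

We follow the construction of Gehring and V\"ais\"al\"a \cite{GV} and keep track of the dilatation. Here $Q=n$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $0<a<1/2$ and $v\in\{\pm1\}^n$ put $\sigma_v^a(x)=v/2+ax$. Let $E_a\subset I=[-1,1]^n$ be the self-similar Cantor set defined by these maps. Its dimension is $n\log2/\log(1/a)$.

Let $a_0=2^{-n-2}$ and $\lambda(x)=\sum_k2^{-k}x_k$. If $x$ and $x'$ lie in different cubes $\sigma^{a_0}_v(I)$, then $|\lambda(x-x')|\ge2^{-n-1}$. By self-similarity, $|\lambda(x-x')|\ge c|x-x'|$ on $E_{a_0}$. So $E_{a_0}$ lies on a Lipschitz graph over a line, and some sense-preserving bi-Lipschitz map $T$ of $\R^n$ takes it into the $x_n$-axis. Let $W$ be the winding map that doubles the polar angle in the $(x_1,x_2)$-plane. Since $n\ge3$, the branch set of $W\circ T$ contains $E_{a_0}$.

Now let $a=1/2-\eps$ with $0<\eps\le1/4$. Define $\Psi$ to be the identity outside $I$. On each shell $\{a\le|x-v/2|_\infty\le1/2\}$, let $\Psi$ preserve the rays from $v/2$ and map the range $[a,1/2]$ of $|x-v/2|_\infty$ affinely and increasingly onto $[a_0,1/2]$. Extend $\Psi$ by the rule $\Psi\circ\sigma_v^a=\sigma_v^{a_0}\circ\Psi$ on $I$, and by continuity. The finite stages of the construction have a common Lipschitz constant, so $\Psi$ is a Lipschitz homeomorphism. It maps $E_a$ onto $E_{a_0}$.

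On the first shells $\ell_\Psi\ge c$, $\|D\Psi\|\le C/\eps$ and $0<J_\Psi\le C/\eps$. The dilatations are the same on all later shells, and $|E_a|=0$. So $\Psi$ is quasiconformal with $K_I(\Psi)\le C/\eps$. The map $f=W\circ T\circ\Psi$ therefore has $K_I(f)\le C/\eps$, and $\dimH\Bf\ge\dimH E_a\ge n-C\eps$. Choose $\eps=C/K$.
\end{proof}

\subsection{Open questions}\label{sec:open}

The mappings $\Psi^{-1}\circ T^{-1}\circ W$ have $K_I\le C\eps^{1-n}$, and the image of their branch set contains $E_a$. So in $\R^n$, $n\ge3$, the best exponent of $K_I$ in the second estimate of Theorem \ref{thm:A} lies between $1/(n-1)$ and $n/(n-1)$.

\begin{question}
What is the optimal order of $Q-\dimH f(\Bf)$ in terms of $K_I$?
\end{question}

The examples in Theorem \ref{thm:B} are Euclidean, and they satisfy $\|Df\|\le CK\ell_f$.

\begin{question}
Is $\dimH\Bf\le Q-c(Q)/H$ whenever $\|Df\|\le H\ell_f$? Can the order $1/K_I$ be improved in a fixed non-abelian Carnot group?
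\end{question}

\section{Smooth approximation of Sobolev mappings}\label{sec:app}

It remains to prove Proposition \ref{prop:id}. We use the mollification by centers of mass of Kleiner, M\"uller and Xie. They treat exponents $p>Q$ on equiregular manifolds in \cite[Appendix A]{KMX1}, and lower exponents on Carnot groups in \cite{KMX2}. We need $p=Q$ on manifolds, so we give the proof. In this section constants may depend on the frames, and all points lie in small fixed neighborhoods of a point $x_0$ and of $f(x_0)$.

\subsection{The rescaled logarithm}

On either manifold put
\[
L_{y,\sigma}(a,b)=\delta_{1/\sigma}\log_{\Phi_{y,\sigma}(a)}\Phi_{y,\sigma}(b).
\]

\begin{lemma}\label{lem:log}
Let $E(a,b)=L_{y,\sigma}(a,b)-a^{-1}\cdot b$, with the product of $\G_y$. If $|a|\le R$, $\sigma\le\sigma_0(R)$, and $\delta_\sigma b$ lies in a fixed small neighborhood of $0$, then
\[
|E(a,b)|+|\partial_aE(a,b)|\le C_R\,\sigma\,(1+\|b\|)^{Q+1}.
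\]
\end{lemma}

\begin{proof}
The map $L_{y,1}(a,b)$ is smooth in $(y,a,b)$ near $a=b=0$. Write $\tau=\|a\|+\|b\|$. By Lemma \ref{lem:geom}(a), the $i$-th component is $O(\tau^{w_i})$. So its Taylor expansion has no monomials of weighted degree less than $w_i$. The part of weighted degree $w_i$ is the limit of the $i$-th component of $L_{y,\sigma}$ as $\sigma\to0$. By \eqref{eq:nil} this limit is $(a^{-1}\cdot b)_i$. The remainder is $O(\tau^{w_i+1})$, and its derivative in $a_j$ is $O(\tau^{(w_i+1-w_j)_+})$. Now use $L_{y,\sigma}(a,b)=\delta_{1/\sigma}L_{y,1}(\delta_\sigma a,\delta_\sigma b)$.
\end{proof}

\subsection{Mollification}

\begin{lemma}\label{lem:moll}
Let $f\in N^{1,Q}_{loc}(M,N)$ be continuous. Near $x_0$ there are smooth maps $f_\eps$ that converge uniformly to $f$ and have the following property. Let $P_\eps$ be the matrix of $df_\eps$ in the two frames, and let $\widetilde P_\eps=\delta_{1/\eps}P_\eps\delta_\eps$. Then $\widetilde P_\eps\to Df$ almost everywhere, and
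\begin{equation}\label{eq:bound}
|(\widetilde P_\eps)_{ij}|\le Cg_\eps^{w_i},\qquad\text{where }\ g_\eps(x)^Q=\av_{B(x,2C_0C_1\eps)}(1+\|Df\|)^Q.
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa\ge0$ be smooth and even, with integral one and support in $\{\|\xi\|<1\}$. Put
\[
k_\eps(x,z)=\eps^{-Q}\kappa(\delta_{1/\eps}\log_xz),\qquad\Theta_\eps(x,y)=\int k_\eps(x,z)\log_yf(z)\,dz.
\]
The kernel is symmetric. By \eqref{eq:nil}, $\int k_\eps(x,z)\,dz\to1$ uniformly, and $|\eps^{w_j}X_jk_\eps(\cdot,z)|\le C\eps^{-Q}$.

In the chart $\log_{f(x_0)}$, the derivative of $y\mapsto\log_yy'$ is within $1/2$ of $-\mathrm{Id}$ for $y,y'$ in a small convex neighborhood $O'$ of $f(x_0)$. We work on a neighborhood of $x_0$ whose image is relatively compact in $O'$. Then $\Theta_\eps(x,\cdot)$ is injective on $O'$ and has invertible derivative. We show in Step 1 that it has a zero, and we call this zero $f_\eps(x)$. By the implicit function theorem, $f_\eps$ is smooth.

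\smallskip
\emph{Step 1: existence and bounds.}
Fix $x$, and put $B=B(x,2C_0\eps)$ and $\sigma=\eps g_\eps(x)$. By absolute continuity of the integral, $\sigma\to0$ uniformly in $x$ as $\eps\to0$. By \eqref{eq:sp} there is $y\in f(B)$ such that $b=\Phi_{y,\sigma}^{-1}\circ f$ satisfies $\av_B\|b\|^{Q+1}\le C$. Consider
\[
\Psi(x',a)=\delta_{1/\sigma}\Theta_\eps(x',\Phi_{y,\sigma}(a))=\int k_\eps(x',z)L_{y,\sigma}(a,b(z))\,dz.
\]
By Lemma \ref{lem:log}, on $\{|a|\le R\}$ the map $\Psi(x,\cdot)$ is within $C_R\sigma$ in $C^1$ of
\[
\Psi_0(a)=\int k_\eps(x,z)\,\big(a^{-1}\cdot b(z)\big)\,dz.
\]
By the Baker--Campbell--Hausdorff formula, the $i$-th component of $\Psi_0$ is $-a_i\int k_\eps(x,z)\,dz$ plus a polynomial in the variables $a_j$ with $w_j<w_i$. The coefficients are bounded, by the moment bound on $b$. So $\Psi_0$ has a polynomial inverse with bounded coefficients. For small $\eps$ it follows that $\Psi(x,\cdot)$ has a zero $a$ with $|a|+|(\partial_a\Psi(x,a))^{-1}|\le C$.

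Thus $f_\eps(x)=\Phi_{y,\sigma}(a)$ exists, and $f_\eps\to f$ uniformly. The bound on the kernel gives $|\eps^{w_j}X_j\Psi(\cdot,a)|\le C$ at $x$. Hence $|\eps^{w_j}X_j(\Phi_{y,\sigma}^{-1}\circ f_\eps)|\le C$ at $x$. By \eqref{eq:nil}, the rescaled frame of $N$ is uniformly non-degenerate on bounded sets. We conclude that $\eps^{w_j}|(P_\eps)_{ij}(x)|\le C\sigma^{w_i}$, which is \eqref{eq:bound}.

\smallskip
\emph{Step 2: convergence.}
Let $x$ be a Lebesgue point of $\|Df\|^Q$ at which \eqref{eq:diff} holds, and put $A=Df(x)$. The maps $b_\eps=\Phi_{f(x),\eps}^{-1}\circ f\circ\Phi_{x,\eps}$ converge to $A$ locally in measure. Together with \eqref{eq:sp}, this shows that they are bounded in $L^q_{loc}$ for every $q<\infty$. So they converge in every $L^q_{loc}$. We have
\[
\delta_{1/\eps}\Theta_\eps\big(\Phi_{x,\eps}(\xi),\Phi_{f(x),\eps}(a)\big)=\int\kappa\big(L_{x,\eps}(\xi,\zeta)\big)\,L_{f(x),\eps}\big(a,b_\eps(\zeta)\big)\,\rho_\eps(\zeta)\,d\zeta,
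\]
where $\rho_\eps\to1$ locally uniformly. By Lemma \ref{lem:log}, this converges in $C^1_{loc}$, as a function of $(\xi,a)$, to
\[
\Psi_\infty(\xi,a)=\int\kappa(\xi^{-1}\cdot\zeta)\,\big(a^{-1}\cdot A\zeta\big)\,d\zeta.
\]
Since $A$ is a linear homomorphism and $\kappa$ is even, $\Psi_\infty(\xi,A\xi)=\int\kappa(\zeta)A\zeta\,d\zeta=0$. The matrix $\partial_a\Psi_\infty$ is triangular with diagonal entries $-1$. By the implicit function theorem, $\Phi_{f(x),\eps}^{-1}\circ f_\eps\circ\Phi_{x,\eps}\to A$ in $C^1$ near $0$. The matrix of the differential of this map at $0$, in the rescaled frames, is $\widetilde P_\eps(x)$. The limit frames in \eqref{eq:nil} equal the standard basis at $0$. Hence $\widetilde P_\eps(x)\to A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:id}]
The functions $g_\eps^Q$ converge in $L^1_{loc}$, so they are locally uniformly integrable. By Lemma \ref{lem:moll}, $\det P_\eps=\det\widetilde P_\eps$ is bounded by $Cg_\eps^Q$ and converges to $J_f$ almost everywhere. It therefore converges in $L^1_{loc}$. If $w_i=1$, then
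\[
(\adj P_\eps)_{ji}=\eps^{w_j-1}(\adj\widetilde P_\eps)_{ji},\qquad|(\adj\widetilde P_\eps)_{ji}|\le Cg_\eps^{Q-1}.
\]
Since $Df$ is block diagonal, it follows that $(\adj P_\eps)_{ji}\to(\adj Df)_{ji}$ in $L^1_{loc}$ for these $i$ and all $j$.

For the smooth maps $f_\eps$, the classical degree formula and Stokes' theorem give
\begin{align*}
\int_D(\psi\circ f_\eps)\det P_\eps&=\int_N\psi(y)\deg(y,f_\eps,D)\,dy,\\
\int\eta\,(\dive Y\circ f_\eps)\det P_\eps&=-\int d\eta\big((\adj P_\eps)(Y\circ f_\eps)\big)
\end{align*}
for small $\eps$ and smooth $\eta$. By uniform convergence, $\deg(\cdot,f_\eps,D)=\deg(\cdot,f,D)$ on the support of $\psi$ for small $\eps$. Letting $\eps\to0$ proves \eqref{eq:deg}, and \eqref{eq:piola} for smooth $\eta$. Mollifying $\eta$ gives \eqref{eq:piola} in general.
\end{proof}

\end{document}
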